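\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\polylog}{polylog}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{open}{Open Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Sparser Exact Preservers for Unweighted Directed Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that any $p\le n$ demand pairs in an $n$-node unweighted directed graph have an exact distance preserver with
\[
n^{o(1)}\cdot\bigl(n^{249/349}p^{200/349}+n\bigr)
\]
edges. This improves the $\widetilde O(n^{5/6}p^{2/3}+n)$ bound of Hoppenworth, Xu and Xu [SODA 2025]. At $p=n$ the exponent drops from $3/2$ to less than $1.2866$. We also give bounds for larger $p$. For every $p=n^\beta$ with $1/2<\beta<2$, our bounds are polynomially smaller than the $\Omega(n^{2/3}p^{2/3})$ edges that weighted graphs can require.
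\end{abstract}

\section{Introduction}

A basic sparsification problem asks how many edges of a graph must be kept so that a given list of distances does not change. It was introduced by Coppersmith and Elkin \cite{CE06}.

\begin{definition}[Distance Preservers]
Let $G$ be an $n$-node graph and let $P$ be a set of $p$ reachable pairs. A subgraph $H$ is a distance preserver of $G,P$ if $\dist_H(s,t)=\dist_G(s,t)$ for all $(s,t)\in P$.
\end{definition}

\begin{table}[ht]
\centering\small
\begin{tabular}{llll}
\hline
Setting & Bound & Exponent at $p=n$ & Source\\
\hline\hline
directed, weighted & $O(\min\{n^{2/3}p+n,\ np^{1/2}\})$ & $3/2$ & \cite{CE06,Bod21}\\
directed, unweighted & $\widetilde O(n^{5/6}p^{2/3}+n)$ & $3/2$ & \cite{HXX25}\\
undirected, unweighted & $O((np\log n)^{2/3}+n)$ & $4/3$ & \cite{GP26}\\
directed, unweighted & $n^{o(1)}(n^{249/349}p^{200/349}+n)$ & $<1.2866$ & this paper\\
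\hline
weighted & $\Omega(n^{2/3}p^{2/3})$ & $4/3$ & \cite{CE06}\\
unweighted & $\Omega(n^{4/5}p^{2/5})$ & $6/5$ & \cite{CE06}\\
\hline
\end{tabular}
\caption{Bounds for exact distance preservers with $p\le n$ demand pairs.}
\end{table}

The classical upper bounds come from consistent tiebreaking. Hoppenworth, Xu and Xu \cite{HXX25} beat them in unweighted directed graphs for $n^{1/2}<p<n$, and Lin \cite{Lin26} obtained subpolynomial savings in weighted graphs. More is known for unweighted undirected graphs. Bodwin and Vassilevska Williams \cite{BV21} conjectured the bound $O(n^{2/3}p^{2/3}+n)$ and proved it for $p\ge n$. After progress by Chen, Chen, Tan and Yang \cite{CCTY26}, Green-Maimon and Parter \cite{GP26} proved it for all $p$ up to a factor $\log^{2/3}n$. These undirected arguments use dense clusters of small diameter, which a directed graph need not have. They also stop at the lower bound for weighted graphs.

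\begin{open}\label{open}
Do unweighted directed graphs have polynomially sparser distance preservers than weighted graphs?
\end{open}

\begin{theorem}[Main Result]\label{thm:main}
Every $n$-node unweighted directed graph with $p=n^\beta$ demand pairs has a distance preserver with at most
\begin{enumerate}
\item $n^{o(1)}\cdot(n^{249/349}p^{200/349}+n)$ edges, if $\beta\le1$;
\item $n^{22/31+o(1)}p^{18/31}$ edges, if $1\le\beta\le 26/21$;
\item $n^{\left(14+5\beta-2\sqrt{9-5(\beta-1)^2}\right)/10+o(1)}$ edges, if $26/21\le\beta\le2$.
\end{enumerate}
In fact, every inclusion-minimal preserver satisfies these bounds.
\end{theorem}

\paragraph{Remark.} We do not determine the optimal exponent. The natural target for $p\le n$ is the lower bound $n^{4/5}p^{2/5}+n$, and whether it is tight remains open.

\medskip\noindent We note three consequences.
\begin{itemize}
\item The bound of \cite{HXX25} improves polynomially wherever it exceeds $n^{1+\Omega(1)}$. In particular, $\sqrt n$ pairs need only $n^{1+o(1)}$ edges, where \cite{HXX25} gives $\widetilde O(n^{7/6})$.
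\item The answer to Open Question \ref{open} is yes for every fixed $\beta\in(1/2,2)$. By the $\Omega(n^{2/3}p^{2/3})$ lower bound of \cite{HXX25}, this remains true if the preserver of the weighted digraph is allowed any given finite stretch.
\item Replacing each edge by two opposite arcs gives the same existence bounds for unweighted undirected graphs. So the bound conjectured in \cite{BV21} is not tight in this range.
\end{itemize}

\section{Technical Overview}

Consider a minimal preserver with $nd=p\ell$ edges, and assign each edge to a demand pair that needs it. The bound $n^{2/3}p^{2/3}$ corresponds to $n\ge d\ell^2$. We prove, up to a factor $n^{o(1)}$, that $n\ge d^{1.49}\ell^2$ when $\ell\ge d\ge n^{\Omega(1)}$.

\paragraph{Cutting.} Divide the assigned edges of each path into runs of $m$ edges. We find a set of about $n(m/\ell)^2$ nodes on which these runs still have degree about $d$. The proof counts pairs of runs for which the distance from the source of one behaves irregularly along the other. Counting such pairs globally, and producing them locally from cuts, is the strategy of Green-Maimon and Parter \cite{GP26}. In a directed graph there are two further difficulties. Distances inside a cluster are unbounded, and two paths can visit the same clusters in opposite orders. We handle the first with a notion of crossing that does not depend on scale. We handle the second by repeatedly applying directed low-diameter decompositions \cite{BNW22} to reweighted graphs.

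\paragraph{Lifting.} If every run has total weight at most $L$, then $2L$ copies of the node set turn the runs into unique paths of a DAG. Such systems are called bridge-free, and were studied in \cite{BHT23,BL25}. We need a stronger bound on them than those papers give. We prove it by passing from an extremal system to a thin order interval, in loose analogy with cap coverings of convex bodies \cite{BL88}. The proof borrows three sampling ideas: labelling nodes by random ancestors \cite{Fin18,JLS19}, random priorities \cite{Coh97}, and pairing a random node with a random path \cite{KP22}.

\paragraph{Contracting.} If the runs have large weight, then a small random set of hubs hits them, as in \cite{UY91}. This is where we use that the graph is unweighted. Contracting to the hubs gives a denser preserver on fewer nodes. We apply this dichotomy twice.

\section{Preliminaries}

\subsection*{Notation}
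We write $A\lesssim B$ for $A\le n^{o(1)}B$, and $A\approx B$ if also $B\lesssim A$. Weights are positive integers unless stated otherwise. An arc is \emph{essential} for a pair if it lies on every shortest path for that pair. In a minimal preserver, every arc is essential for some demand pair.

\subsection*{Definitions}
\begin{definition}[Path Systems]
A \emph{system} consists of $N$ points and $p$ sequences of distinct points, called paths. If it has $I$ point--path incidences, its \emph{degree} is $I/N$ and its \emph{length} is $I/p$. A \emph{subsystem} replaces each path by zero or more disjoint subsequences, and may drop unused points. The \emph{step graph} has a separate arc for each consecutive pair of each path.

A system is \emph{bridge-free} if its step graph is acyclic and each path is the only walk between its ends. A system with weighted steps is \emph{geodesic} if each path is the unique shortest walk between its ends.
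\end{definition}

Both properties pass to subsystems, where the weights of merged steps are added. We use two standard facts about a system of degree $d$ and length $\ell$.
\begin{itemize}
\item \emph{Averaging.} If it is a disjoint union of systems, then one of them has degree at least $d/2$ and length at least $\ell/2$. This follows from $I=(dN+\ell p)/2$.
\item \emph{Pruning.} Repeatedly deleting points of degree below $d/3$ and paths with fewer than $\ell/3$ points leaves a nonempty subsystem.
\end{itemize}

\begin{lemma}\label{lem:tails}
In a weighted digraph, give some pairs disjoint sets of arcs, each arc being essential for its pair. For each pair, list the tails of its arcs in path order, and weight the steps by distance. The resulting system is geodesic.
\end{lemma}
\begin{proof}
Let $x$ precede $y$ on a path $\pi$ of the system, and take a walk of weight $\dist(x,y)$ from $x$ to $y$ in the step graph. Expand each step along a shortest path of its own pair. This gives a shortest $x\leadsto y$ path, which must leave $x$ by the arc given to $\pi$. So the first step belongs to $\pi$, and we continue by induction.
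\end{proof}

\begin{lemma}[Lifting]\label{lem:lift}
Suppose a geodesic system has $N$ points, degree $d$ and length $\ell$, and all its paths have weight at most $L$. Then there is a bridge-free system with $2LN$ points, degree $d/2$ and length $\ell$.
\end{lemma}
\begin{proof}
Use the points $(v,h)$ with $0\le h<2L$. Lift each path $L$ times, with starting heights $0,\dots,L-1$, so that each step raises the height by its weight. A walk between the ends of a lifted path projects to a shortest walk, so it is that lifted path.
\end{proof}

In a strongly connected digraph, put $\rho(u,v)=\dist(u,v)+\dist(v,u)$, and let $B(v,\Delta)$ be the $\rho$-ball of radius $\Delta$. A \emph{potential} is an integer function $\phi$ with $\phi(v)-\phi(u)\le\dist(u,v)$ for all $u,v$. The \emph{slack} of a $u\leadsto v$ walk is its weight minus $(\phi(v)-\phi(u))$. A sequence is \emph{monotone} for an ordered partition if it visits the parts in nondecreasing order.

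\begin{lemma}[Directed Decomposition \cite{BNW22}]\label{lem:ldd}
Fix a strongly connected digraph on at most $n$ nodes, a potential, and a power of two $\Delta$. There is a random ordered partition into parts of $\rho$-diameter at most $\Delta$ such that any fixed walk with slack $\lambda$ and at most $2n$ arcs is monotone with probability $1-O(\lambda\log^2n/\Delta+n^{-9})$.
\end{lemma}
\begin{proof}
For nonnegative integer weights $w$ on an $n$-node digraph, \cite{BNW22} removes each arc $e$ with probability $O(w(e)\log^2n/D+n^{-10})$ so that every remaining strongly connected component has weak diameter at most $D$. Apply this to the slacks with $D=\Delta/2$, rescaling and adding isolated nodes if necessary. Order the components topologically. Replacing weights by slacks does not change $\rho$.
\end{proof}

The slack of a closed walk is its weight, and a monotone closed walk lies in one part.

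\section{Exact Distance Preserver Upper Bound}

This section derives Theorem \ref{thm:main} from two lemmas, which are proved in Sections \ref{sec:cut} and \ref{sec:bf}.

\subsection{Ingredient 1: the Cutting Lemma}

\begin{lemma}[Cutting Lemma]\label{lem:cut}
Fix $c,\delta>0$ and let $n$ be large. Consider a geodesic system with $N\le n$ points, step weights at most $n^c$, degree $d\ge n^{1/c}$ and length $\ell$. Suppose each path is a concatenation of \emph{runs} of exactly $m\ge n^{1/c}$ points. Then there is a subsystem with degree at least $d/n^\delta$, length at least $m/n^\delta$ and at most $n^\delta N(m/\ell)^2$ points, each of whose paths lies within one run.
\end{lemma}

\subsection{Ingredient 2: Bridge-Free Systems}

Let $\Phi(x,y)=x+2y+2\sqrt{xy}$.

\begin{lemma}[Bridge-Free Lemma]\label{lem:bf}
Fix $x,y>0$. A bridge-free system of degree $\gtrsim n^x$ and length $\gtrsim n^y$ has $\gtrsim n^{\Phi(x,y)}$ points.
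\end{lemma}

\subsection{Main Argument}

Call $(\nu,x,y,w)$ \emph{feasible} if, for an infinite sequence of $n$, there is a weighted minimal preserver with $N\le n$ nodes, $I$ arcs and $p$ demand pairs such that
\[
N\lesssim n^\nu,\qquad I\gtrsim n^{\nu+x},\qquad I/p\gtrsim n^y,\qquad\text{all weights are }\lesssim n^w.
\]

\begin{lemma}\label{lem:step}
Let $(\nu,x,y,w)$ be feasible with $x,y>0$. Then $\nu\ge x+2y$. Moreover, for all $0<s<y$ and $t>0$, either
\begin{enumerate}
\item[(i)] $\nu\ge x+2y+2\sqrt{xs}-w-t$, or
\item[(ii)] $(\nu-t,\ x+t-s,\ y-s,\ w+t)$ is feasible.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $H$ be the preserver and put $m=\lceil n^s\rceil$, so that $pm=o(I)$. Assign each arc to a demand pair for which it is essential, and apply Lemma \ref{lem:tails}. Divide the paths into runs of $m$ points, dropping the remainders. The subsystem given by Lemma \ref{lem:cut} has no parallel steps, so its number of points is at least half its degree. Letting $\delta\to0$ gives $\nu+2s-2y\ge x$. Letting $s\to0$ proves the first assertion.

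For the second, perturb each weight $\omega$ to $n^7\omega+\xi$, with the $\xi$ independent and uniform in $\{1,\dots,n^5\}$. By the isolation lemma \cite{MVV87}, a given pair has a tie with probability at most $n^2/n^5$. So we may fix a perturbation under which all shortest paths are unique. Call these paths \emph{canonical}. They are also shortest for the original weights.

Random sampling gives a set of $\lesssim n^{\nu-t}$ \emph{hubs} that meets every canonical path with at least $n^t$ nodes. Cut the canonical demand paths at the hubs into segments. Each segment has original weight $\lesssim n^{w+t}$. Form a graph on the hubs with one arc for each distinct hub-to-hub segment, carrying its original weight. In this graph, let $H'$ be a minimal preserver for the pairs (first hub, last hub) of the demand paths.

A \emph{link} is a segment that is an arc of $H'$, or the first or last segment of a demand path. Every demand pair has a shortest path that is a concatenation of links. So every arc $e$ of $H$ is essential, under the original weights, for the ends of some link. Otherwise we could reroute every link around $e$, contradicting minimality. Assign $e$ to one such link.

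Suppose the links with fewer than $m$ assigned arcs receive at least $I/2$ arcs. Then $H'$ has at least $I/(2m)-2p\ge I/(4m)$ arcs. If this happens for infinitely many $n$, then (ii) holds.

Otherwise, at least $I/4$ arcs can be grouped into runs, each consisting of $m$ successive assigned arcs of one link. Give each link to one demand path of which it is a segment. We apply Lemma \ref{lem:tails} to the tails of the grouped arcs in two ways.
\begin{itemize}
\item Listed along demand paths, they form a geodesic system for the perturbed weights. It has degree $\gtrsim n^x$ and length $\gtrsim n^y$.
\item Listed along runs, they form a geodesic system for the original weights. Its paths have weight $\lesssim n^{w+t}$.
\end{itemize}
Apply Lemma \ref{lem:cut} to the first system. The result is a subsystem of the second, so we may lift it using the original weights. Lemma \ref{lem:bf} now gives
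\[
(\nu+2s-2y+\delta)+(w+t)\ge\Phi(x-\delta,s-\delta).
\]
Letting $\delta\to0$ gives (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By passing to subsequences, it suffices to consider minimal preservers with $n^{1+x+o(1)}$ arcs and $n^{\beta+o(1)}$ pairs. Put $y=1+x-\beta$. The claimed bounds are at least $\max\{n,p\}$, so we may assume $x,y>0$. The tuple $(1,x,y,0)$ is feasible.

Suppose $\beta\le1$, so that $y\ge x$. We claim that
\begin{equation}\label{eq:main}
1\ge1.49x+2y.
\end{equation}
Apply Lemma \ref{lem:step} with $s=0.25x$ and $t=0.51x$. Alternative (i) is \eqref{eq:main}. Under (ii), the tuple
\[
(1-0.51x,\ 1.26x,\ y-0.25x,\ 0.51x)
\]
is feasible. Apply the lemma to it with $s=0.56x$ and $t=0.95x$. Since $\sqrt{1.26\cdot0.56}=0.84$, alternative (i) reads
\[
1-0.51x\ge1.26x+2y-0.5x+1.68x-1.46x,
\]
which is \eqref{eq:main}. Under (ii), the tuple $(1-1.46x,\ 1.65x,\ y-0.81x,\ 1.46x)$ is feasible. The first assertion of the lemma then gives $1-1.46x\ge1.65x+2y-1.62x$, which is again \eqref{eq:main}. Substituting for $y$ yields $x\le\frac{100}{349}(2\beta-1)$, which is Item 1.

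For general $\beta$, apply the lemma once with $t=s+\frac23\sqrt{xs}$. Alternative (i), and alternative (ii) followed by the first assertion, both give
\[
1\ge x+2y+\tfrac43\sqrt{xs}-s\qquad(0<s<y).
\]
If Item 2 fails, then $x>\frac9{31}(2\beta-1)$, and so $y-\frac49x>(26-21\beta)/31\ge0$. Taking $s=\frac49x$ gives $1\ge\frac{13}9x+2y$, a contradiction. For Item 3, let $s\to y$ to get $1\ge x+y+\frac43\sqrt{xy}$, and solve for $x$ using $x-y=\beta-1$.
\end{proof}

\section{Proving the Cutting Lemma}\label{sec:cut}

Fix a small $\eps>0$. In this section the constants in $n^{O(\eps)}$ depend only on $c$, while polylogarithmic factors may depend on $\eps$. We make each step graph strongly connected by adding arcs of a sufficiently large weight $n^{O(1)}$. For a path $\pi$, let $\phi_\pi$ be the distance from its first point. This is a potential for which $\pi$ has slack zero.

\subsection{Ordering the Paths}

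\begin{lemma}\label{lem:order}
Under the hypotheses of Lemma \ref{lem:cut}, there is a subsystem on a point set $X$, with $p_1$ paths and degree at least $d/n^{O(\eps)}$, and an ordered partition of $X$ into \emph{slabs}, such that:
\begin{enumerate}
\item Every path is monotone.
\item Every nonempty intersection of a path with a slab, called a \emph{fragment}, has at least $m/n^{O(\eps)}$ points, all from one run.
\item The number $F$ of fragments satisfies $|X|(p_1/F)^2\le n^{O(\eps)}N(m/\ell)^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $K=n^\eps$ and $M=n^{\eps^2/8}$, and let $C=\Theta(\log^6n)$ be a power of two. All scales $\Delta$ are powers of two. For an incidence $\iota=(\pi,v)$, put $\mu_\iota(\Delta)=|\pi\cap B(v,\Delta)|$, always measured on the original path. We maintain a shrinking set of \emph{live} incidences, starting with those on paths of at least $\ell/2$ points.

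\paragraph{Step 1: choosing a region.}
For each live $\iota$, choose a scale $\Delta_0\le n^{O(1)}$ that minimizes $|B(v,\Delta)|/\mu_\iota(\Delta/C)^{2-\eps}$ subject to $\mu_\iota(\Delta/C)\ge m$. Losing a polylogarithmic factor, we may assume that all live incidences have the same $\Delta_0$ and satisfy $\ell_0\le\mu_\iota(\Delta_0/C)<2\ell_0$, for some integer $\ell_0\ge m$. Comparing with a scale so large that the balls contain everything gives
\begin{equation}\label{eq:size}
|B(v,\Delta_0)|\le16n^\eps N(\ell_0/\ell)^2.
\end{equation}

Apply Lemma \ref{lem:ldd} with the zero potential and diameter $\Delta_0/2$. The subpath spanned by $\pi\cap B(v,\Delta_0/C)$ lies on a closed walk of weight at most $2\Delta_0/C$. So for some outcome, half of the live incidences lie on subpaths of at least $\ell_0$ points inside one part. Keep only these. Cut the maximal such subpaths into subpaths of between $\ell_0$ and $2\ell_0$ points, and regard these as our paths. By averaging, some part $X$ contains $p_0$ paths and $\gtrsim\max\{d|X|,p_0\ell_0\}$ live incidences. Restrict to $X$.

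Let $U=\bigcap_{v\in X}B(v,\Delta_0)$. For $v\in X$ we have $X\subseteq B(v,\Delta_0/2)\subseteq U\subseteq B(v,\Delta_0)$. Hence, for live $\iota$ and every scale with $\mu_\iota(\Delta/C)\ge m$,
\begin{equation}\label{eq:growth}
|B(v,\Delta)\cap U|\ge|U|\cdot\min\{1,\ \mu_\iota(\Delta/C)/(2\ell_0)\}^{2-\eps}.
\end{equation}
This is trivial for $\Delta\ge\Delta_0$, and follows from the choice of $\Delta_0$ otherwise. If $\ell_0\le Km$, put $p_1=p_0$ and go to Step 4 with the trivial partition.

\paragraph{Step 2: a first common potential.}
Let $\Delta_1$ be the largest scale with $\mu_\iota(\Delta_1)\le\ell_0/K$. Make it the same for all live incidences by pigeonholing. Discard paths with less than half the average number of live incidences. By \eqref{eq:growth}, the ball $B(v,2C\Delta_1)$ contains a $1/(4K^2)$ fraction of $U$ for each live $(\pi,v)$. So some $z\in U$ is within $\rho$-distance $2C\Delta_1$ of the first live points of $p_1\gtrsim p_0/K^2$ paths. Keep these paths.

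From its first live point on, each of them has slack at most $2C\Delta_1$ for the potential $\dist(z,\cdot)$. Split it into at most $2CM^2+1$ subpaths of slack at most $\Delta_1/M^2$, and keep the one with the most live incidences. There remain $\gtrsim p_1\ell_0/M^2$ live incidences.

\paragraph{Step 3: refining the order.}
Given a partition, the \emph{piece} of a path in a part is the subpath between its first and last live points there. At the start of round $j$ we have a scale $\Delta_j$ and an ordered partition of $U$ such that:
\begin{enumerate}
\item[(a)] There are $\gtrsim p_1\ell_0/M^2$ live incidences, and the live points of each path are monotone.
\item[(b)] For live $(\pi,v)$ and every scale $\Delta\le\Delta_j/C$, the part of $v$ contains at least a $1-j/\log n$ fraction of $B(v,\Delta)\cap U$.
\item[(c)] Each part has a potential for which all its pieces have slack at most $\Delta_j/M^2$.
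\end{enumerate}
The trivial partition works for $j=1$.

The range $[C\Delta_j/M^2,\Delta_j/M]$ contains $\Omega(\log n/\log\log n)$ disjoint windows of ratio $C^2$, and $1\le\mu_\iota\le n$. So $\mu_\iota$ grows by only a polylogarithmic factor across one of them. After pigeonholing, there are a scale $\Delta_{j+1}$ in this range and a number $\mu\le\ell_0/K$ with
\[
\mu_\iota(\Delta_{j+1})\approx\mu_\iota(\Delta_{j+1}/C^2)\approx\mu\qquad\text{for all live }\iota.
\]
For each part, apply Lemma \ref{lem:ldd} to the whole graph with that part's potential and diameter $\Delta_{j+1}$, and use the result to refine the part. By (c), each piece is monotone with probability $1-o(1)$. The probability that $v$ is separated from more than a further $1/\log n$ fraction of $B(v,\Delta)\cap U$ is $O(\Delta\log^3n/\Delta_{j+1}+n^{-8})$, by Markov's inequality. This sums to $o(1)$ over the scales $1\le\Delta\le\Delta_{j+1}/C$, and smaller balls are singletons. So for some outcome we can restore (a) and (b) by discarding at most half of the live incidences.

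Each new piece has $\lesssim\mu$ live points. If $\mu_\iota(\Delta_{j+1}/C^2)<m$ for some live $\iota$, then $\mu\lesssim m$ and we stop. This happens within a constant number of rounds, since the scale drops by a factor $M$ in each. Otherwise, (b) and \eqref{eq:growth} at scale $\Delta_{j+1}/C$ show that the number of parts with live incidences is $\kappa\lesssim(\ell_0/\mu)^{2-\eps}$. We use this to restore (c).

Fix paths $\pi,\sigma$. Let $y,y'$ be the first and last live points of $\sigma$ in parts where $\pi$ has a piece. By monotonicity, $\pi$ has points $x,x'$ in the parts of $y,y'$ with $x$ no later than $x'$. We have
\begin{align*}
\dist(y,y')&\le\dist(y,x)+\dist(x,x')+\dist(x',y'),\\
\phi_\pi(y')-\phi_\pi(y)&\ge\dist(x,x')-\dist(y',x')-\dist(x,y).
\end{align*}
So $\sigma[y,y']$ has $\phi_\pi$-slack at most $2\Delta_{j+1}$. Hence the piece of $\sigma$ has $\phi_\pi$-slack above $\Delta_{j+1}/M^2$ in at most $2M^2$ of the common parts.

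Give each part the potential $\phi_\pi$ of a uniformly random path with a piece there, and discard the pieces that violate (c). Treat separately the parts with at most $T$ pieces and those with more. The expected number of discarded pieces is then at most $\kappa T+2M^2p_1^2/T$, which is $O(Mp_1\sqrt\kappa)$ for the best $T$. The number of live incidences on these pieces is
\[
\lesssim Mp_1\ell_0(\mu/\ell_0)^{\eps/2}\le Mp_1\ell_0K^{-\eps/2}=p_1\ell_0/M^3.
\]
So (a) survives, and the round is complete.

\paragraph{Step 4: forming slabs.}
We now have $\gtrsim p_1\ell_0/M^2$ live incidences, and each path has $\lesssim Km$ of them in each part. Number the parts in order. For each live incidence, take the smallest dyadic interval of parts that contains it and at least $m$ live points of its path, or the whole range if there is none. Keep the incidences with the most common interval size, and let the intervals of this size be the slabs.

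Each path now has $\lesssim Km$ live points per slab. It has live points in $O(\ell_0/m)$ slabs and in $O(\ell_0/m)$ runs. So grouping the live incidences by path, slab and run gives $O(p_1\ell_0/m)$ groups. Discard groups of less than half the average size. Each path then has $n^{O(\eps)}$ groups per slab, and we keep one of them. This leaves $F\ge p_1\ell_0/(mn^{O(\eps)})$ fragments, each with at least $m/n^{O(\eps)}$ points. The degree bound follows from $p_1\ell_0\gtrsim d|X|/K^2$, and Item 3 follows from \eqref{eq:size}.
\end{proof}

\subsection{Counting Crossings}

We now work in the step graph of the subsystem from Lemma \ref{lem:order}. For paths $\pi,\sigma$ and points $x\in\pi$, $y\in\sigma$, put
\[
g(x,y)=(\phi_\pi-\phi_\sigma)(x)-(\phi_\pi-\phi_\sigma)(y).
\]
This integer is nondecreasing as $x$ advances along $\pi$ or $y$ advances along $\sigma$.

\begin{definition}[Crossing]
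A fragment of $\pi$ \emph{crosses} a fragment of $\sigma$ in the same slab if there are a point $x$ of the first and points $y,y'$ of the second with
\[
g(x,y')-g(x,y)>n^{-2\eps}\max\{|g(x,y)|,\ |g(x,y')|\}.
\]
\end{definition}

\begin{claim}\label{clm:few}
There are $O(p_1^2n^{2\eps}\log n)$ crossings.
\end{claim}
\begin{proof}
Fix $\pi,\sigma$. Both are monotone, so the intervals $[g(x,y),g(x,y')]$ from different slabs have disjoint interiors. Their endpoints are integers of absolute value $n^{O(1)}$. For each $i$, only $O(n^{2\eps})$ of these intervals have their largest absolute value in $[2^i,2^{i+1})$.
\end{proof}

\begin{lemma}\label{lem:local}
Let a family of fragments, viewed as a system on $X$, have degree $d_1\ge d/n^{O(\eps)}$. Then it contains a fragment $e_0$ such that the fragments crossed by $e_0$ have a subsystem of degree at least $d_1/n^{O(\eps)}$ and length at least $m/n^{O(\eps)}$.
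\end{lemma}
\begin{proof}
Losing a logarithmic factor in length, restrict to the points with degree in $[d_2,2d_2]$ for some $d_2\ge d_1/2$. Lift the fragments as in Lemma \ref{lem:lift}. The lift has $n^{O(1)}$ points. Choose a subsystem of it whose degree $d_*$, length $\ell_*$ and number of points $N_*$ maximize $d_*\ell_*/N_*^\eps$. Since $d_*\le2d_2$ and $\ell_*\le m$, we get $d_*\ge d_1/n^{O(\eps)}$ and $\ell_*\ge m/n^{O(\eps)}$. Maximality also gives:
\begin{quote}
$(*)$ Any further subsystem with degree at least $d_*/\polylog n$ and length at least $\ell_*/\polylog n$ has at least $d_*N_*/\polylog n$ incidences.
\end{quote}

\paragraph{Cleaning.}
Let $k=\lceil\log^2n\rceil$ and $q=\lfloor\ell_*/(2k)\rfloor$. Cut the paths into $P$ paths of exactly $kq$ points, keeping at least half of the incidences. The $i$th group of $q$ incidences of each path forms its \emph{layer} $i$. Start with all points in one \emph{cell}, and apply the following rules while possible.
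\begin{itemize}
\item If a point has fewer than $d_*/(20k^2)$ incidences in some layer, delete those incidences.
\item If a path has lost more than half of some layer, delete the path.
\item Suppose a cell can be split into two sides, met by $P_1$ and $P_2$ paths, so that fewer than $\min\{P_1,P_2\}/k$ paths meet both. Delete those paths and split the cell.
\end{itemize}
The first rule deletes at most $Pq/10$ incidences, so the second deletes at most $P/5$ paths. Charging to the side with fewer paths shows that the third deletes $O(P\log P/k)=o(P)$ paths. Fix a final cell that contains a path. All paths below are from this cell. They form a connected family, so they come from one slab.

For a suitable $\theta=1/\polylog n$, every set $\mathcal Q$ of fewer than $\theta P$ paths shares layer-$i$ points with at least $|\mathcal Q|/4$ other paths, for every $i$. To see this, consider the points at which $\mathcal Q$ has at least half of the layer-$i$ incidences. If they carried $|\mathcal Q|q/4$ layer-$i$ incidences of $\mathcal Q$, these incidences would violate $(*)$. So the other points carry at least $|\mathcal Q|q/4$ layer-$i$ incidences of $\mathcal Q$, and at least as many of other paths. Each other path accounts for at most $q$ of them.

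\paragraph{Values of the potentials.}
For a path $e$ that comes from $\pi$, let $f_e(v,h)=\phi_\pi(v)-h+\text{const}$, with the constant chosen so that $f_e=0$ on $e$. This integer function is nonincreasing along all paths.

Start from $\{e\}$ and add neighbours in layers $1,2,\dots,k$ in turn. The set grows by a factor $5/4$ each time, until it has $\theta P$ paths. The last point of each is reachable from $e$, so it has $f_e\le0$. In the same way, using layers $k,k-1,\dots,2$, we find $\theta P$ paths whose first points reach $e$ and so have $f_e\ge0$. Except on $e$ itself, these first points have $f_e\ge1$. Equality with zero would give a second shortest walk from the start of $\pi$ to a point of $\pi$.

\paragraph{Finding crossings.}
For $\lambda>0$, call $(e,e')$ \emph{steep} if $f_e$ drops by at least $\lambda/\Lambda$ along $e'$, where $\Lambda=\lceil k^2/\theta\rceil$. Fix $e$, and let $A(t)$ count the paths on which $f_e$ takes a value at least $t$. For $t>0$, at least $\theta P$ paths meet $\{f_e<t\}$. By the third rule, at least $\theta A(t)/k$ paths meet both $\{f_e<t\}$ and $\{f_e\ge t\}$.

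Suppose $e$ had fewer than $\theta A(\lambda)/(2k)$ steep partners $e'$. Then $A(t+\lambda/\Lambda)\le(1-\theta/(2k))A(t)$ for all $0<t\le\lambda$. Iterating gives $A(\lambda)=0$, a contradiction. The same argument applies to $-f_e$. So if $E(\lambda)$ counts the pairs $(e,e')$ with $\max_{e'}|f_e|\ge\lambda$, then at least $\theta E(\lambda)/(4k)$ pairs are steep.

We have $E(1)\gtrsim P^2$, while $E(\lambda)=0$ for some $\lambda=n^{O(1)}$. Take the first $\lambda\in\{1,n^\eps,n^{2\eps},\dots\}$ with $E(n^\eps\lambda)\le\theta E(\lambda)/(16k)$. It is reached in a constant number of steps, so $E(\lambda)\gtrsim P^2$. Hence $\gtrsim P^2$ steep pairs satisfy both $|f_e|<n^\eps\lambda$ on $e'$ and $|f_{e'}|<n^\eps\lambda$ on $e$. For lifted points $\hat x\in e$ and $\hat y\in e'$ above $x,y$, we have $g(x,y)=-f_{e'}(\hat x)-f_e(\hat y)$. So for each of these pairs, the fragment of $e$ crosses the fragment of $e'$.

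Choose $e$ with $\gtrsim P$ such partners, and let $e_0$ be its fragment. The partners form a system of degree $\gtrsim d_*$ and length $\gtrsim\ell_*$. Prune it, project it to $X$, and merge paths that come from the same fragment. Distinct paths through one lifted point come from distinct fragments. So neither the minimum degree nor the minimum number of points on a path decreases in the projection.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:cut}]
By Claim \ref{clm:few}, half of the fragments cross at most $n^{O(\eps)}p_1^2/F$ others each. These fragments have degree $d_1\ge Fm/(n^{O(\eps)}|X|)\ge d/n^{O(\eps)}$. Apply Lemma \ref{lem:local} to them. The resulting subsystem has at most $n^{O(\eps)}mp_1^2/F$ incidences. Dividing by its degree, its number of points is at most
\[
n^{O(\eps)}|X|(p_1/F)^2\le n^{O(\eps)}N(m/\ell)^2.
\]
It remains to take $\eps$ small in terms of $c$ and $\delta$.
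\end{proof}

\section{Proving the Bridge-Free Lemma}\label{sec:bf}

\subsection{An Extremal System}

Let $\mathcal A$ be the set of pairs $x,y>0$ for which there are bridge-free systems with $N\to\infty$ points, degree at least $N^{x-o(1)}$ and length at least $N^{y-o(1)}$. Since $\Phi$ is homogeneous, it suffices to prove $\Phi\le1$ on $\mathcal A$. Suppose this fails.

Two paths of a bridge-free system share at most one point. Counting pairs of points and pairs of paths gives $N\ge d(\ell-1)$ and $Nd\ge\ell^2(d-1)$. So $x+y\le1$ and $y\le1/2$ on $\mathcal A$. Therefore $\Phi\le1$ at the limit points of $\mathcal A$ on the axes. The other limit points belong to $\mathcal A$ by diagonalization. Hence $\Phi$ attains a maximum $\Phi_*>1$ at some $(x,y)\in\mathcal A$.

Take the corresponding systems. By maximality, their degree and length are $d\approx N^x$ and $\ell\approx N^y$, where $\lesssim$ now hides $N^{o(1)}$. Let $p$ be the number of paths. The partial derivatives satisfy $(\Phi_x-1)(\Phi_y-2)=1$. Choose constants $a,b$ with
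\[
\max\{1,\Phi_x/\Phi_*\}<a<\Phi_x,\qquad\max\{2,\Phi_y/\Phi_*\}<b<\Phi_y.
\]
Then $(a-1)(b-2)<1$. For a small constant $0<\eta<\min\{x,y\}/2$ and all $u,v\in[0,\eta]$, we have $\Phi(x-u,y-v)/\Phi_*\ge1-au-bv$. The maximality of $\Phi_*$ therefore gives:
\begin{quote}
(E) For $1\le U,V\le N^\eta$, every bridge-free system with degree $\gtrsim d/U$ and length $\gtrsim\ell/V$ has $\gtrsim N/(U^aV^b)$ points.
\end{quote}
We will find a system that violates (E). Put
\[
B=N^\gamma,\qquad Q=N^\tau,\qquad R=\lceil B^{b+1}\rceil,\qquad r_j=Q^j,
\]
where the constant $\gamma>0$ is small in terms of $a,b,\eta$, and $\tau>0$ is small in terms of $a,b,\gamma$. Let $J$ be the least integer with $r_J\ge R^{2b+1}$. It is bounded by a constant. All values of $U,V$ used below are at most $N^\eta$.

\begin{claim}\label{clm:reg}
Changing $N,p,d,\ell$ by factors $N^{o(1)}$, we may assume the following. Every point has degree $\approx d$. There are nested partitions of a topological order into intervals, called \emph{blocks} of levels $0,\dots,J$, with one block at level $0$. Every nonempty intersection of a path with a level-$j$ block has $\approx\ell/r_j$ points.
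\end{claim}
\begin{proof}
Cut the paths into paths of $\lfloor\ell/2\rfloor$ points, dropping the remainders. Split each point of degree above $2d$ into points of degree $\Theta(d)$. The system stays bridge-free.

Consider the dyadic intervals of a topological order. For each incidence, follow the intervals that contain it, and count the points of its path in each. For all but an $O(1/\log N)$ fraction of the incidences, this count never drops by more than a factor $\log^2N$ in one step. For these incidences and each $j$, record the first depth at which the count is at most $\ell/r_j$. Keep the incidences with the most common tuple of depths, and use these depths as the levels.

There remain $\gtrsim p\ell$ incidences, and $\lesssim pr_j$ nonempty intersections at level $j$. Repeatedly delete any point or intersection whose number of incidences falls below $1/(2J+4)$ times the initial average for its kind. This removes at most half of the incidences.
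\end{proof}

\subsection{Thin Order Intervals}

Write $u\le v$ if $u$ reaches $v$ in the step graph. Sample $R$ random points. Write $u\preceq v$ if every sampled point that reaches $u$ also reaches $v$. This is a preorder, and $u\le v$ implies $u\preceq v$. Two points are in the same \emph{class} if the same sampled points reach them. Let
\[
D(u,v)=\{z: u\preceq z\preceq v\}.
\]

\begin{claim}\label{clm:thin}
For some sample, $\gtrsim p$ paths $\pi$ have subsequences $\pi^\circ$ of $\gtrsim\ell$ points such that
\begin{enumerate}
\item $|D(u,v)|\le N/B$ whenever $u$ precedes $v$ on some $\pi^\circ$, and
\item the points of all the $\pi^\circ$ lie in at most $QR^b$ classes.
\end{enumerate}
\end{claim}
\begin{proof}
Let $f(u)$ be the number of points reachable from $u$. Divide the points into $O(B)$ \emph{zones}, on each of which $f$ varies by at most $N/B$. Call a point \emph{poor} if it has fewer than $s=N/(QB^b)$ ancestors, or fewer than $s$ descendants, in its own zone.

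Let $Z$ be the set of points that are poor for lack of ancestors, and suppose it carries a tenth of the incidences. Give $Z$ random priorities. Label each $u\in Z$ by the point $z\in Z$ of highest priority that is in the zone of $u$ and satisfies $u\le z$. Each label is used fewer than $s$ times. Along a path within a zone the candidate sets are nested, so $O(\log N)$ labels appear in expectation. Splitting the paths by label thus gives degree $\gtrsim d$ and length $\gtrsim\ell/B$. By averaging, the points with one label violate (E). The argument for descendants is symmetric.

Similarly, a path meets at most $R+1$ classes. By averaging and (E), the classes with fewer than $N/(QR^b)$ points carry less than a tenth of the incidences. Let $\pi^\circ$ consist of the points of $\pi$ that are not poor and not in such a class. This gives the required sizes and Item 2.

Since $N/\ell\gtrsim d$, every path has fewer than $s/2$ points. Also $Rs/N\ge B/Q$. So with high probability, for every $\pi$ and every $u\in\pi^\circ$, the sample contains points $u^-\le u\le u^+$ in the zone of $u$ with $u^+\notin\pi$. Let $v$ follow $u$ on $\pi$. Bridge-freeness gives $u^+\not\le v$. Hence every point of $D(u,v)$ is reachable from $u^-$ and not from $u^+$. There are $f(u^-)-f(u^+)\le N/B$ such points.
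\end{proof}

Give each level-$j$ block the cost $1/r_j$, and put $v_j=N/(Q^2r_j^{b-1})$.

\begin{definition}[Small Sets]
A set is \emph{$(j,k)$-small} if at most $v_j$ of its points remain after removing some blocks of levels at most $j$ and total cost at most $k/Q$.
\end{definition}

We only use $k\le J+1$. By Claim \ref{clm:reg}, the removed blocks then contain $\lesssim\ell/Q$ points of any one path.

Split each $\pi^\circ$ into consecutive thirds, recursively, to depth $J+1$. Every resulting \emph{segment} $\sigma$ has $\gtrsim\ell$ points. Let $D(\sigma)=D(u,v)$, where $u,v$ are its ends. This set contains $\sigma$ and depends only on the classes of $u$ and $v$, which we call the \emph{type} of $\sigma$. Stop considering any $\pi^\circ$ that has a segment whose type occurs on fewer than $p/(Q^3R^{2b})$ paths. This excludes at most $p/Q$ paths.

For a remaining segment $\sigma$ of depth $k$, let $j(\sigma)$ be the largest $j\le J$ for which $D(\sigma)$ is $(j,k)$-small. By Claim \ref{clm:thin}, this exists and
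\begin{equation}\label{eq:r}
r_{j(\sigma)}\ge B^{1/(b-1)}/Q^3.
\end{equation}
Also $j(\sigma)<J$. Indeed, $D(\sigma)$ contains segments of $p/(Q^3R^{2b})$ paths, and each keeps $\gtrsim\ell$ points when the blocks are removed. As degrees are $\approx d$, there remain $\gtrsim N/(Q^3R^{2b})$ points, which is more than $v_J$.

Passing from a segment to one of its thirds cannot decrease $j(\cdot)$. Start with $\pi^\circ$, and pass to a third with larger value as long as there is one. We stop at a segment $\sigma$ of depth $k\le J$ whose thirds $\sigma_1,\sigma_2,\sigma_3$ all have the same value $j$ as $\sigma$. Fix a pair $(j,k)$ shared by $\gtrsim p$ of these \emph{chosen} segments, and write $r=r_j$. From here on, the constants in $Q^{O(1)}$ depend only on $a$ and $b$.

\begin{claim}\label{clm:flux}
For every chosen $\sigma$, the set $D(\sigma_1)$ has at least $N/(r^{b-1}Q^{O(1)})$ points, and the set $D(\sigma_3)$ meets at least $p/(r^{b-2}Q^{O(1)})$ paths of the system.
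\end{claim}
\begin{proof}
Neither set is $(j+1,k+1)$-small. In particular $|D(\sigma_1)|>v_{j+1}$, which is the first assertion.

The set $Y=D(\sigma_3)$ is contained in $D(\sigma)$, so it is $(j,k)$-small. Remove the blocks that witness this. Then remove each level-$j$ block that contains more than $Qv_j/r$ of the remaining points of $Y$. The additional cost is at most $1/Q$, so more than $v_{j+1}$ points remain. They form a union of sets $Y\cap A$, where $A$ is a level-$j$ block and $|Y\cap A|\le N/(Qr^b)$.

Fix such a block $A$. The paths $\pi$ with $\pi\cap A\subseteq Y$ carry less than half of the incidences on $Y\cap A$. Otherwise they would form a system of degree $\gtrsim d$ and length $\gtrsim\ell/r$ on $Y\cap A$, violating (E). Summing over $A$, there are $\gtrsim dv_{j+1}r/\ell$ pairs $(\pi,A)$ for which $\pi\cap A$ has points both inside and outside $Y$. But $Y$ meets each path in a contiguous stretch, and so does each block. So each path is in at most two such pairs. Since $dN/\ell\approx p$, the claim follows.
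\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:bf}]
Choose a point $u$ and a path $\pi$ independently and uniformly at random. Let $v$ be the last point of $\pi$ for which $D(u,v)$ is $(j,k)$-small, if there is one.

Fix a chosen $\sigma$. Suppose that $u\in D(\sigma_1)$ and that $\pi$ contains a point $v'\in D(\sigma_3)$. Then $D(u,v')\subseteq D(\sigma)$ is $(j,k)$-small. So $v$ exists and $v'\le v$, which gives $\sigma_2\subseteq D(u,v)$. By Claim \ref{clm:flux}, this happens with probability at least $1/(r^{2b-3}Q^{O(1)})$.

So some $(j,k)$-small set contains the middle thirds of $p/(r^{2b-3}Q^{O(1)})$ chosen segments. Remove the witnessing blocks. We obtain a bridge-free system on at most $N/r^{b-1}$ points, with length $\gtrsim\ell$ and degree at least $d/(r^{b-2}Q^{O(1)})$. By (E),
\[
r^{b-1}\le r^{a(b-2)}Q^{O(1)},\qquad\text{that is,}\qquad r^{1-(a-1)(b-2)}\le Q^{O(1)}.
\]
The exponent of $r$ is positive, so this contradicts \eqref{eq:r} when $\tau$ is small enough.
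\end{proof}

\begin{thebibliography}{CCTY26}\small
\bibitem[BHT23]{BHT23} G. Bodwin, G. Hoppenworth and O. Trabelsi. Bridge girth: A unifying notion in network design. FOCS 2023.
\bibitem[BL88]{BL88} I. B\'ar\'any and D. G. Larman. Convex bodies, economic cap coverings, random polytopes. \emph{Mathematika} 35, 1988.
\bibitem[BL25]{BL25} G. Bodwin and T. Le. Improved online reachability preservers. SODA 2025.
\bibitem[BNW22]{BNW22} A. Bernstein, D. Nanongkai and C. Wulff-Nilsen. Negative-weight single-source shortest paths in near-linear time. FOCS 2022.
\bibitem[Bod21]{Bod21} G. Bodwin. New results on linear size distance preservers. \emph{SIAM J. Comput.} 50, 2021.
\bibitem[BV21]{BV21} G. Bodwin and V. Vassilevska Williams. Better distance preservers and additive spanners. \emph{ACM Trans. Algorithms} 17, 2021.
\bibitem[CCTY26]{CCTY26} Y. Chen, Y. Chen, Z. Tan and M. Yang. Improved bounds on distance preservers. arXiv:2611.05878.
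\bibitem[CE06]{CE06} D. Coppersmith and M. Elkin. Sparse sourcewise and pairwise distance preservers. \emph{SIAM J. Discrete Math.} 20, 2006.
\bibitem[Coh97]{Coh97} E. Cohen. Size-estimation framework with applications to transitive closure and reachability. \emph{J. Comput. Syst. Sci.} 55, 1997.
\bibitem[Fin18]{Fin18} J. T. Fineman. Nearly work-efficient parallel algorithm for digraph reachability. STOC 2018.
\bibitem[GP26]{GP26} N. Green-Maimon and M. Parter. Distance preservers of nearly conjectured size. arXiv:2612.23379.
\bibitem[HXX25]{HXX25} G. Hoppenworth, Y. Xu and Z. Xu. New separations and reductions for directed preservers and hopsets. SODA 2025; arXiv:2411.08151.
\bibitem[JLS19]{JLS19} A. Jambulapati, Y. P. Liu and A. Sidford. Parallel reachability in almost linear work and square root depth. FOCS 2019.
\bibitem[KP22]{KP22} S. Kogan and M. Parter. New diameter-reducing shortcuts and directed hopsets: Breaking the $O(\sqrt n)$ barrier. SODA 2022.
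\bibitem[Lin26]{Lin26} P. Lin. Weighted distance preservers via four-path tail swaps. arXiv:2612.47691.
\bibitem[MVV87]{MVV87} K. Mulmuley, U. Vazirani and V. Vazirani. Matching is as easy as matrix inversion. \emph{Combinatorica} 7, 1987.
\bibitem[UY91]{UY91} J. D. Ullman and M. Yannakakis. High-probability parallel transitive-closure algorithms. \emph{SIAM J. Comput.} 20, 1991.
\end{thebibliography}

\end{document}
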